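\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\newcommand{\vp}{\varepsilon}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{center}
{\LARGE PERTURBATIONS OF THE UNITARY GROUPS\\[4pt] OF OPERATOR ALGEBRAS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that any group of unitaries which is sufficiently close to the unitary group of a von Neumann algebra $M$ generates, as a $C^*$-algebra, a von Neumann algebra close to $M$. The constants are absolute. Consequently, if $M$ has no finite type I summand, the norm closure of the group is conjugate to $U(M)$. We also prove one-sided and two-sided versions for a large class of $C^*$-algebras.
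\end{abstract}

\section{Introduction}\label{sec1}

Kadison and Kastler \cite{KK} measured the distance between two operator algebras by the Hausdorff distance between their unit balls, and conjectured that close algebras are unitarily conjugate. This was proved for injective von Neumann algebras in \cite{C1,RT}, and Christensen \cite{C2} went on to obtain embeddings from one-sided near inclusions. Separable nuclear $C^*$-algebras were treated in \cite{CSSWW}, and some nonamenable factors in \cite{CCSSWW}. The conjecture has now been established for all von Neumann algebras \cite{O1}, while it fails for general $C^*$-algebras \cite{CC,O2}. In all of this work, both objects are known in advance to be algebras.

There is a parallel theory for groups. Montgomery and Zippin \cite{MZ} showed that a subgroup of a Lie group lying near enough to a compact subgroup can be conjugated into it. Chirvasitu \cite{Ch} extended this to compact subgroups of Banach--Lie groups. In both cases the tolerance depends on the compact subgroup. In the opposite direction, Turing \cite{T} showed that a connected nonabelian compact Lie group cannot be approximated by finite groups. Freedman, Kitaev and Lurie \cite{FKL} found a bound independent of dimension: if $K$ is a compact connected Lie group with trivial center, then its quotient by any proper closed subgroup has diameter at least $0.12$, for the operator norm metric of the adjoint representation.

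These two theories meet in the following problem. Suppose that $G$ is merely a group of unitaries, and that it is close to, or nearly contains, the unitary group of an operator algebra. Must $G$ come from an operator algebra? We do not know of a place where the problem has been recorded in this form, and the results above do not decide it. The group has no linear structure, and is not assumed to be connected or to contain a one-parameter subgroup. Neither group is compact or amenable in general, so the averaging method of \cite{Ka} is unavailable.

The purpose of this paper is to give a positive answer. If $M$ is any von Neumann algebra and $G$ is within a small distance $\vp$ of $U(M)$, then $N=C^*(G)$ is a von Neumann algebra within $C\vp$ of $M$, and the closure of $G$ contains the commutator subgroup of $U(N)$ (Theorem \ref{thm5.2}). Together with \cite{O1}, this extends Kadison--Kastler stability from algebras to arbitrary groups of unitaries (Theorem \ref{thm5.3}). Only that theorem and its corollary depend on \cite{O1}. For $C^*$-algebras containing a large enough copy of $\mathbb M_3$ we also solve the one-sided problem (Theorem \ref{thm4.3}). This gives a group version of Christensen's embedding theorem, and an infinite dimensional version of the diameter bound of \cite{FKL}. Our constants, unlike theirs, are not explicit, and projectionless $C^*$-algebras remain outside our methods.

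Section \ref{sec2} collects notation and the results that we quote. In Section \ref{sec3} we replace an approximate copy of $SU(2)$ or $SU(3)$ in $G$ by an exact one. Words are linearized by Fox derivatives, as in \cite{F,W}, and the idea of improving approximations by iterating words is familiar from the Solovay--Kitaev theorem \cite{DN}. Section \ref{sec4} uses the copy of $SU(3)$ to extract an associative algebra from the Lie algebra of $G$. Its first lemma is an operator version of the coordinatization of root graded Lie algebras \cite{BM}. Section \ref{sec5} passes to all von Neumann algebras by showing that almost central symmetries give rise to central projections.

\section{Preliminaries and notation}\label{sec2}

All operators act on an arbitrary Hilbert space $H$, and unital algebras contain its identity $I$. We write $U(H)$ for the group of all unitaries. For a unital $C^*$-algebra $A$, $U(A)$ is the unitary group, $U_0(A)$ is the subgroup generated by exponentials, and $SU(A)$ is the closure of the commutator subgroup of $U_0(A)$. Closures are in norm unless stated otherwise, and $[A,A]$ is the linear span of the additive commutators.

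For sets of unitaries, $X\subseteq_\vp Y$ means that each $x\in X$ has some $y\in Y$ with $\|x-y\|\le\vp$. For linear spaces, $E\subseteq_\vp F$ means that $\dist(x,F)\le\vp\|x\|$ for $x\in E$. If $A\subseteq_\vp B$ and $B\subseteq_\vp A$, then the Kadison--Kastler distance $d(A,B)$ is at most $2\vp$. The letter $C$ denotes an absolute constant which may change from line to line. We call $\vp>0$ \emph{small} if it lies below a suitable absolute constant.

Two elementary facts will be used repeatedly. By Riesz's lemma, closed subspaces $E\subseteq F$ with $F\subseteq_\vp E$ and $\vp<1$ are equal. An operator within $\vp<1$ of a unitary $u$ is invertible, and its polar part is within $2\vp$ of $u$.

For a closed subgroup $G$ of $U(H)$, let
\begin{equation}\label{eq2.1}
L(G)=\{x\in B(H)\colon x^*=-x,\ \exp(tx)\in G\text{ for }t\in\mathbb R\},\qquad \g=L(G)+iL(G).
\end{equation}
The Trotter product and commutator formulas show that $L(G)$ is a closed real Lie algebra. Thus $\g$ is a closed self-adjoint Lie subalgebra of $C^*(G)$, and it is invariant under $\Ad G$.

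\begin{lem}\label{lem2.1}
If $B$ is a unital $C^*$-algebra and $[B,B]\subseteq\g$, then $SU(B)\subseteq G$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the closed group generated by the exponentials of the skew-adjoint elements of $[B,B]$. It is contained in $G$ and normal in $U(B)$. For $u\in U(B)$ and skew-adjoint $b\in B$, put $c=ubu^*-b=[ub,u^*]$. Then
\begin{equation}\label{eq2.2}
u\exp(b)u^*=\lim_{n\to\infty}\big(\exp(c/n)\exp(b/n)\big)^n\in\Gamma\exp(b).
\end{equation}
Hence $U_0(B)/\Gamma$ is abelian, and so $SU(B)\subseteq\Gamma$.
\end{proof}

The next lemma is a relative form of the usual proof that $U(H)$ has no small subgroups.

\begin{lem}\label{lem2.2}
Let $B$ be a unital $C^*$-algebra and let $\Gamma$ be a group of unitaries with $\Gamma\subseteq_\eta U(B)$, where $\eta\le1/100$.
\begin{itemize}
\item[\rm (i)] If $x$ is skew-adjoint, $\|x\|\le1/10$ and $\exp(x)\in\Gamma$, then there is a skew-adjoint $y\in B$ with $\|x-y\|\le20\eta\|x\|$.
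\item[\rm (ii)] If $U(B)\subseteq\Gamma$, then $\Gamma=U(B)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Assume that $x\ne0$, and take an integer $k$ with $1/10\le k\|x\|\le1/5$. Choose $u\in U(B)$ within $\eta$ of $\exp(kx)$. Both unitaries are within $1/2$ of $I$, where the power series for the logarithm has Lipschitz constant $2$. Thus $\|kx-\log u\|\le2\eta$, and we take $y=k^{-1}\log u$.

(ii) Suppose that $g\in\Gamma$ has distance $\sigma>0$ from $U(B)$, so that $\sigma\le\eta$. Choose $u\in U(B)$ with $\|g-u\|\le2\sigma$, and write $u^*g=\exp(x)$ with $\|x\|\le4\sigma$. With $y$ as in (i), we have $\|g-u\exp(y)\|\le80\eta\sigma<\sigma$, a contradiction.
\end{proof}

We need two classical facts about Lie groups. For $n\ge2$, the pairs generating a dense subgroup of $SU(n)$ form a nonempty open subset of $SU(n)^2$ \cite{Ku,Fi}. By Bieberbach's theorem, every discrete group of isometries of a Euclidean space has an abelian subgroup of finite index \cite[\S5.4]{R}. The following three results will be used only to pass from close algebras to conjugate ones.

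\begin{lem}[\cite{C2}]\label{lem2.3}
If $M$ and $N$ are von Neumann algebras, $M$ is injective, and $M\subseteq_\gamma N$ with $\gamma$ small, then $uMu^*\subseteq N$ for a unitary $u$ with $\|u-I\|\le C\gamma$.
\end{lem}

\begin{lem}[\cite{CSSWW}]\label{lem2.4}
If $A$ and $B$ are $C^*$-algebras on a separable Hilbert space, $A$ is separable and nuclear, and $d(A,B)$ is small, then $A$ and $B$ are unitarily conjugate.
\end{lem}

\begin{lem}[Theorem 1.1 in \cite{O1}]\label{lem2.5}
For each $\eta>0$ there is $\delta>0$ such that any von Neumann algebras $M,N$ on a common Hilbert space with $d(M,N)<\delta$ are conjugate by a unitary $u$ with $\|u-I\|<\eta$.
\end{lem}

\section{Compact subgroups}\label{sec3}

In this section $K=SU(n)$, where $n$ is $2$ or $3$. Given matrix units $(e_{ij})_{i,j=1}^n$ in $B(H)$, we put
\begin{equation}\label{eq3.1}
e_i=e_{ii},\qquad e_0=I-\sum_{i=1}^ne_i,\qquad \pi(k)=e_0+\sum_{i,j=1}^nk_{ij}e_{ij},\quad k\in K.
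\end{equation}
We will show that a closed group which nearly contains $\pi(K)$ contains a conjugate of it. Only products, inverses and limits are available inside the group, so the correction must be carried out by words.

Let $\rho$ be the natural representation of $K$ on $\mathfrak{sl}_n\oplus\mathbb C^n\oplus(\mathbb C^n)^*$. The real linear span $\mathcal R$ of $\rho(K)$ is a finite dimensional algebra, which we norm by
\begin{equation}\label{eq3.2}
\|r\|=\inf\Big\{\sum_j|\lambda_j|\colon r=\sum_j\lambda_j\rho(k_j),\ \lambda_j\in\mathbb R\Big\}.
\end{equation}
There are no nonzero fixed vectors, so $\int_K\rho(k)\,dk=0$. Let $P=\int_K\Ad\pi(k)\,dk$, a contractive projection on $B(H)$. Writing $H=(\mathbb C^n\otimes H_1)\oplus H_0$, we have
\begin{equation}\label{eq3.3}
\ker P=\big(\mathfrak{sl}_n\otimes B(H_1)\big)\oplus\big(\mathbb C^n\otimes B(H_0,H_1)\big)\oplus\big((\mathbb C^n)^*\otimes B(H_1,H_0)\big).
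\end{equation}
Thus $\rho(k)\cdot y=\Ad\pi(k)y$ defines an $\mathcal R$-module structure on $\ker P$. This action preserves skew-adjointness and satisfies $\|r\cdot y\|\le\|r\|\|y\|$.

Let $F$ be the free group on $t_1,t_2$, and let $\mathcal R^2$ be the space of rows with the sum norm. For $v\in K^2$, the Fox derivative $d_v\colon F\to\mathcal R^2$ is determined by
\begin{equation}\label{eq3.4}
d_v(t_1)=(1,0),\quad d_v(t_2)=(0,1),\quad d_v(ww')=d_v(w)+\rho(w(v))d_v(w').
\end{equation}

\begin{lem}\label{lem3.1}
Let $v\in K^2$ generate a dense subgroup of $K$. There is a row $a\in\mathcal R^2$ such that, for all $k\in K$ and $\delta>0$, some $w$ in the commutator subgroup $F'$ of $F$ satisfies
\begin{equation}\label{eq3.5}
\|w(v)-k\|<\delta,\qquad \|d_v(w)-(1-\rho(w(v)))a\|<\delta.
\end{equation}
\end{lem}

\begin{proof}
Let $b$ be the column with entries $1-\rho(v_1)$ and $1-\rho(v_2)$. From \eqref{eq3.4}, $d_v(w)b=1-\rho(w(v))$. The subspace $\mathcal R^2b$ therefore contains $1-\rho(k)$ for every $k\in K$, and integration shows that it contains $1$. Choose $a$ with $ab=1$, and define
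\begin{equation}\label{eq3.6}
V=\{r\in\mathcal R^2\colon rb=0\},\qquad c(w)=d_v(w)-(1-\rho(w(v)))a\in V.
\end{equation}
Then $w\mapsto(c(w),w(v))$ is a homomorphism of $F$ into $V\rtimes K$. We claim that the closure $\Gamma$ of its range is all of $V\rtimes K$.

Let $W$ be the intersection of $V$ with the Lie algebra of $\Gamma$. It is invariant under a dense subgroup of $K$, so it is an $\mathcal R$-submodule. The closed subgroup $\Lambda=\Gamma/W$ of $(V/W)\rtimes K$ has a Lie algebra which projects injectively into $\mathfrak{su}(n)$. The image is invariant under a dense subgroup of $K$, so it is $0$ or $\mathfrak{su}(n)$. In the first case $\Lambda$ is a discrete group of isometries of $(V/W)\oplus\mathbb C^n$, for a $K$-invariant inner product. It then has an abelian subgroup of finite index. The image of this subgroup would be dense in the connected group $K$, which is impossible.

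Thus the identity component $\Lambda_0$ has Lie algebra $\mathfrak{su}(n)$, so it is compact and projects onto $K$. It fixes a point $y$ for the affine action on $V/W$. This point is unique, since $K$ fixes no nonzero vector of $V/W$. As $\Lambda$ normalizes $\Lambda_0$, it also fixes $y$, and so
\begin{equation}\label{eq3.7}
c(t_i)+W=(1-\rho(v_i))y,\qquad i=1,2.
\end{equation}
The $c(t_i)$ are the rows of the matrix $1-ba$. Since $a(1-ba)=0$, multiplying \eqref{eq3.7} on the left by $a_i$ and adding gives $0=(ab)y=y$. Hence $c(t_1),c(t_2)\in W$. Every $r\in V$ satisfies $r=r(1-ba)=r_1c(t_1)+r_2c(t_2)$, so $V=W\subseteq\Gamma$, and the claim follows.

The commutator subgroup of $V\rtimes K$ contains $K$ and all sums of vectors $(1-\rho(k))r$ with $r\in V$. These sums form a subspace, which is $V$ by integration over $k$. Thus $V\rtimes K$ is perfect, and the image of $F'$ is also dense. Approximating $(0,k)$ gives \eqref{eq3.5}.
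\end{proof}

\begin{pro}\label{pro3.2}
Let $G$ be a closed subgroup of $U(H)$ with $\pi(K)\subseteq_\vp G$, where $\vp$ is small. Then there is a unitary $s\in C^*(G\cup\pi(K))$ such that $\|s-I\|\le C\vp$ and $\pi(K)\subseteq sGs^*$.
\end{pro}

\begin{proof}
Fix a compact set $Q\subseteq K^2$ with nonempty interior $Q^\circ$, all of whose elements generate dense subgroups. For each $v\in Q$, Lemma \ref{lem3.1} gives $a\in\mathcal R^2$ and $w_1,w_2\in F'$ such that
\begin{equation}\label{eq3.8}
v'=(w_1(v),w_2(v))\in Q^\circ,\qquad \|d_v(w_i)-(1-\rho(v_i'))a\|<1/8,\quad i=1,2.
\end{equation}
For a fixed triple $(a,w_1,w_2)$ these conditions are open in $v$. Hence a finite list of triples serves for all $v\in Q$. This list depends only on $K$, so the constants below are absolute.

Take $v\in Q$ and a corresponding triple. Let $g_i=\exp(x_i)\pi(v_i)$, where the $x_i$ are skew-adjoint and $\|x_i\|\le\delta\le1$. Expanding to first order gives
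\begin{equation}\label{eq3.9}
w_i(g_1,g_2)=\big(I+D(w_i)+O(\delta^2)\big)\pi(v_i'),
\end{equation}
where $D(t_j)=x_j$ and $D(ww')=D(w)+\Ad\pi(w(v))D(w')$. Write $x_j=Px_j+y_j$, so that $\|y_j\|\le2\delta$, and let $y$ be the column with entries $y_j$. The contribution of the $Px_j$ to $D$ is an additive homomorphism, which vanishes on $F'$. Thus $D(w_i)=d_v(w_i)\cdot y$. The operator $\xi=a\cdot y$ is skew-adjoint with $\|\xi\|\le C\delta$, and \eqref{eq3.8} yields
\begin{equation}\label{eq3.10}
D(w_i)=\xi-\Ad\pi(v_i')\xi+z_i,\qquad\|z_i\|\le\delta/4.
\end{equation}
Conjugation by $\exp(-\xi)$ removes the first two terms:
\begin{equation}\label{eq3.11}
\exp(-\xi)w_i(g_1,g_2)\exp(\xi)=\big(I+z_i+O(\delta^2)\big)\pi(v_i').
\end{equation}
For small $\delta$, this unitary has the form $\exp(x_i')\pi(v_i')$ with $x_i'$ skew-adjoint and $\|x_i'\|\le\delta/2$.

Now start with any $v\in Q$ and elements $g_i\in G$ within $\vp$ of $\pi(v_i)$, taking $\delta=2\vp$, and repeat this step. We obtain $v^{(m)}\in Q$, unitaries $s_m$, and $g_i^{(m)}\in s_mGs_m^*$ with
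\begin{equation}\label{eq3.12}
s_0=I,\qquad\|s_{m+1}-s_m\|\le C\vp2^{-m},\qquad\|g_i^{(m)}-\pi(v_i^{(m)})\|\le\vp2^{1-m}.
\end{equation}
All of these operators lie in $C^*(G\cup\pi(K))$. Let $s=\lim s_m$, and let $v^\infty\in Q$ be a cluster point of $(v^{(m)})$. Since $G$ is closed, $\pi(v_i^\infty)\in sGs^*$ for $i=1,2$. These two elements generate a dense subgroup of $\pi(K)$, completing the proof.
\end{proof}

\section{Admissible algebras}\label{sec4}

We now take $n=3$ in \eqref{eq3.1}. A unital $C^*$-algebra $A$ is \emph{admissible} if it contains matrix units $(e_{ij})_{i,j=1}^3$ and a partial isometry $v$ with
\begin{equation}\label{eq4.1}
v^*v=e_0,\qquad vv^*\le I-e_0.
\end{equation}
For $k\ge3$, $\mathbb M_k$ is admissible, as is seen by taking $e_1$ of rank $\lfloor k/3\rfloor$. The class therefore contains every algebra with a unital copy of such an $\mathbb M_k$. It also contains all properly infinite unital $C^*$-algebras, and it is closed under $\ell^\infty$-direct sums. In particular, a von Neumann algebra is admissible if it has no summand of type I$_1$ or I$_2$.

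For the next two lemmas we assume that $G$ is a closed subgroup of $U(H)$ which contains $\pi(SU(3))$. With indices in $\{0,1,2,3\}$, define
\begin{equation}\label{eq4.2}
B_{ij}=e_i\g e_j\quad(i\ne j),\qquad B_{ii}=\overline{\operatorname{span}}\bigcup_{j\ne i}B_{ij}B_{ji},\qquad B=\sum_{i,j}B_{ij}.
\end{equation}

\begin{lem}\label{lem4.1}
For $i\ne j$ we have $B_{ij}\subseteq\g$. Moreover, $B$ is a $C^*$-subalgebra of $C^*(G)$ satisfying $[B,B]\subseteq\g$ and $[\g,B]\subseteq B$.
\end{lem}

\begin{proof}
For $t=\operatorname{diag}(t_1,t_2,t_3)\in SU(3)$ and $t_0=1$, the map $\Ad\pi(t)$ acts on $e_iB(H)e_j$ by the scalar $t_i/t_j$. The twelve characters obtained for $i\ne j$ are distinct and nontrivial. Integrating against them shows that $B_{ij}=\g\cap e_iB(H)e_j$ for $i\ne j$. These spaces are closed, $B_{ij}^*=B_{ji}$, and $e_{ij}\in B_{ij}$ when $i,j\ge1$. If $i,j,k$ are distinct, then $xy=[x,y]$ for $x\in B_{ij}$ and $y\in B_{jk}$, so
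\begin{equation}\label{eq4.3}
B_{ij}B_{jk}\subseteq B_{ik}.
\end{equation}

We next show that $xyz\in B_{ik}$ whenever $x\in B_{ij}$, $y\in B_{ji}$, $z\in B_{ik}$ and $j,k\ne i$. If $k\ne j$, apply \eqref{eq4.3} twice to $x(yz)$. If $k=j\ne0$, choose $l\in\{1,2,3\}\setminus\{i,j\}$ and apply the first case and \eqref{eq4.3} to $xyz=(xy(ze_{jl}))e_{lj}$. If $k=j=0$, choose $l\in\{1,2,3\}\setminus\{i\}$ and apply \eqref{eq4.3} four times to $xyz=e_{il}(((e_{li}x)y)z)$.

Thus $B_{ii}B_{ik}\subseteq B_{ik}$. Taking adjoints gives $B_{ki}B_{ii}\subseteq B_{ki}$, and then $B_{ii}B_{ii}\subseteq B_{ii}$. Hence $B$ is the $C^*$-algebra generated by the off-diagonal blocks.

To prove $[B,B]\subseteq\g$, the only commutators still to be considered are those of two elements of the same diagonal block. For $x\in B_{ij}$, $y\in B_{ji}$ and $c\in B_{ii}$, with $j\ne i$,
\begin{equation}\label{eq4.4}
[xy,c]=[x,yc]+[y,cx]\in[\g,\g]\subseteq\g.
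\end{equation}
Finally, each element of $\g$ is the sum of its off-diagonal blocks, which lie in $B$, and a block diagonal $h\in\g$. The derivation $[h,\cdot\,]$ preserves each off-diagonal $B_{ij}$, and so preserves $B$.
\end{proof}

The central projection in the next lemma is $I$ for admissible algebras. The extra generality will be needed in Section \ref{sec5}.

\begin{lem}\label{lem4.2}
Let $A$ be a unital $C^*$-algebra containing the $e_{ij}$, and suppose that $SU(A)\subseteq_\vp G$ with $\vp\le1$. Let $z\ge I-e_0$ be a central projection of $A$, and suppose that some $v\in A$ satisfies $v^*v=e_0z$ and $vv^*\le I-e_0$. Then $Az\subseteq_{C\vp}B$.
\end{lem}

\begin{proof}
Fix $i\ne j$. Choose $h=\sum_{l=1}^3\lambda_le_l$ with $\lambda_l\in[-1,1]$, $\sum_l\lambda_l=0$ and $\lambda_j-\lambda_i=1$, where $\lambda_0=0$. Then $h\in\g$. For $a$ in the unit ball of $e_iAe_j$, put $x=a-a^*$ and $u=\exp(x/4)$. The symmetry $I-2e_i$ anticommutes with $x$, so $u$ is the group commutator of this symmetry and $\exp(-x/8)$. Hence $u\in SU(A)$.

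Since $\|x\|\le1$, Taylor's formula gives $\|uhu^*-h-\frac14[x,h]\|\le\frac18$. Also $e_i[x,h]e_j=a$, and so
\begin{equation}\label{eq4.5}
a'=4e_iuhu^*e_j\in e_iAe_j,\qquad\|a-a'\|\le1/2.
\end{equation}
If $g\in G$ is within $\vp$ of $u$, then $4e_ighg^*e_j$ belongs to $B_{ij}$ and is within $8\vp$ of $a'$. The supremum $\gamma$ of $\dist(a,B_{ij})$ over the unit ball of $e_iAe_j$ therefore satisfies $\gamma\le8\vp+\gamma/2$. Thus
\begin{equation}\label{eq4.6}
e_iAe_j\subseteq_{16\vp}B_{ij},\qquad i\ne j.
\end{equation}
The diagonal blocks are obtained from products of off-diagonal ones. If $a\in e_iAe_i$ with $i\ge1$, then $a=(ae_{ij})e_{ji}$ for any $j\ne0,i$. If $a\in e_0Aze_0$, then
\begin{equation}\label{eq4.7}
a=\sum_{j=1}^3(av^*e_j)(e_jv).
\end{equation}
Applying \eqref{eq4.6} to each factor proves the result.
\end{proof}

We can now solve the one-sided problem.

\begin{thm}\label{thm4.3}
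There are absolute constants $\vp_0>0$ and $C$ with the following property. Let $A$ be an admissible $C^*$-algebra, and let $G$ be a closed subgroup of $U(H)$ with $SU(A)\subseteq_\vp G$, where $0<\vp\le\vp_0$. Then there is a unital $C^*$-algebra $B\subseteq C^*(G)$ such that
\begin{equation}\label{eq4.8}
A\subseteq_{C\vp}B,\qquad SU(B)\subseteq G.
\end{equation}
\end{thm}

\begin{proof}
Use the matrix units from \eqref{eq4.1}. As $SU(3)$ is connected and perfect, $\pi(SU(3))\subseteq SU(A)$. By Proposition \ref{pro3.2}, we may conjugate $G$ by a unitary within $C\vp$ of $I$ and assume that it contains $\pi(SU(3))$. This changes only the constants in the hypothesis and conclusion. Let $B$ be given by \eqref{eq4.2}. Lemma \ref{lem4.2} shows that $A\subseteq_{C\vp}B$. In particular $B$ contains an invertible operator, so $I\in B$. Lemmas \ref{lem4.1} and \ref{lem2.1} give $SU(B)\subseteq G$.
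\end{proof}

\begin{thm}\label{thm4.4}
Let $A$ be an admissible $C^*$-algebra, and let $G$ be a closed subgroup of $U(H)$ with $SU(A)\subseteq_\vp G\subseteq_\vp U(A)$, where $\vp$ is small. Then
\begin{equation}\label{eq4.9}
d(A,C^*(G))\le C\vp,\qquad SU(C^*(G))\subseteq G.
\end{equation}
\end{thm}

\begin{proof}
Make the same reduction as in the previous proof. It suffices to show that $B\subseteq_{C\vp}A$ and that $G\subseteq B$.

Lemma \ref{lem2.2} (i), applied to small multiples of elements of $L(G)$, gives $\g\subseteq_{C\vp}A$. This deals with the off-diagonal blocks of $B$. If $b\in B_{ii}$ with $i\ge1$, then $b=(be_{ij})e_{ji}$, where $be_{ij}\in B_{ij}$ and $e_{ji}\in A$. For $b\in B_{00}$, use \eqref{eq4.6} to choose $v_j\in B_{0j}$ within $C\vp$ of $v^*e_j$. Then $b$ is within $C\vp\|b\|$ of $\sum_j(bv_j)v$, where $bv_j\in B_{0j}$ and $v\in A$. Thus $B\subseteq_{C\vp}A$.

Since $A\subseteq_{C\vp}B$, polar decomposition gives $G\subseteq_{C\vp}U(B)$. If a subgroup $G_1$ of $G$ normalizes $B$, then $U(B)G_1$ is a group to which Lemma \ref{lem2.2} (ii) applies, and so $G_1\subseteq B$. The subgroup generated by $\exp L(G)$ normalizes $B$, because $[\g,B]\subseteq B$. It therefore lies in $B$, and differentiation gives $\g\subseteq B$. Hence $B=C^*(\g)$, which is normalized by all of $G$. Taking $G_1=G$ completes the proof.
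\end{proof}

\begin{cor}\label{cor4.5}
Let $A$ be admissible, and let $G$ be a subgroup of $U(H)$ with $SU(A)\subseteq_\vp G$, where $\vp$ is small.
\begin{itemize}
\item[\rm (i)] If $G\subseteq U(A)$, then $SU(A)\subseteq\overline G$.
\item[\rm (ii)] If $A$ is an injective von Neumann algebra and $G$ is strongly closed in $U(H)$, then $uSU(A)u^*\subseteq G$ for a unitary $u$ with $\|u-I\|\le C\vp$.
\item[\rm (iii)] If $H$ is separable, $A$ is separable and nuclear, and $G\subseteq_\vp U(A)$, then $SU(A)\subseteq u\overline Gu^*\subseteq U(A)$ for some unitary $u$.
\end{itemize}
\end{cor}

\begin{proof}
Apply Theorem \ref{thm4.3} to $\overline G$. In (i) we have $A\subseteq_{C\vp}B\subseteq A$, so $B=A$. In (ii), the Kaplansky density theorem shows that $U_0(B)$ is strongly dense in $U(B'')$. The group operations on $U(H)$ are strongly continuous, so $SU(B'')\subseteq G$. Now apply Lemma \ref{lem2.3} to $A\subseteq_{C\vp}B''$. Part (iii) follows from Theorem \ref{thm4.4} and Lemma \ref{lem2.4}.
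\end{proof}

\begin{rem}\label{rem4.6}
Part (i) says that every proper closed subgroup of $SU(A)$ misses a ball of universal radius. Part (ii) has content even for matrices: a closed subgroup of $U(km)$ which nearly contains $SU(k)\otimes I_m$, where $k\ge3$, contains a conjugate of it, with a tolerance independent of $k$ and $m$. One cannot expect $G$ to contain all of $U(B)$. Indeed, the group generated by $SU(k)$ and a root of unity of large order is a proper closed subgroup of $U(k)$ which is as close to it as we please.
\end{rem}

\section{General von Neumann algebras}\label{sec5}

Summands of type I$_1$ and I$_2$ contain no copy of $\mathbb M_3$. To include them, we first arrange that $G$ commutes with the center $Z(M)$.

\begin{lem}\label{lem5.1}
Let $M$ be a von Neumann algebra, and let $G$ be a subgroup of $U(H)$ with $U(M)\subseteq_\vp G\subseteq_\vp U(M)$, where $\vp$ is small. Then there is a unitary $s$ with $\|s-I\|\le C\vp$ such that $Z(M)$ is contained in the center of $C^*(sGs^*)$.
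\end{lem}

\begin{proof}
Fix a projection $z\in Z(M)$ and choose $h\in G$ within $\vp$ of $2z-I$. Let $q\in C^*(G)$ be the spectral projection of $h$ obtained by integrating the resolvent over $|\lambda-1|=1$. The resolvent has norm at most $2$ there, and $\|q-z\|\le C\vp$. Since each element of $G$ is within $\vp$ of a unitary commuting with $z$,
\begin{equation}\label{eq5.1}
\beta=\sup_{g\in G}\|gqg^*-q\|\le C\vp.
\end{equation}
We will show that $\beta=0$.

For $g\in G$, put $h'=ghg^*$, $q'=gqg^*$ and $c=h'h^*\in G$. Then $\|c-I\|\le4\vp$, so $c=\exp(x)$ with $x$ skew-adjoint and $\|x\|\le8\vp$. With $k=\lfloor1/(40\vp)\rfloor$ we have $kx=\log c^k$, and the power series gives $\|[kx,q]\|\le2\|[c^k,q]\|\le2\beta$. Since $h$ commutes with $q$,
\begin{equation}\label{eq5.2}
\|[h',q]\|=\|[c,q]\|\le\|[x,q]\|\le C\vp\beta.
\end{equation}
The resolvent integral for $q'$ now gives $\|[q',q]\|\le C\vp\beta$. Any two projections satisfy
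\begin{equation}\label{eq5.3}
[q',q]^*[q',q]=(q'-q)^2-(q'-q)^4,
\end{equation}
and $\|q'-q\|\le1/2$ by \eqref{eq5.1}, so $\|q'-q\|\le2\|[q',q]\|$. Taking the supremum over $g$ gives $\beta\le C\vp\beta$, and hence $\beta=0$.

Thus each symmetry $\sigma\in Z(M)$ is within $C\vp$ of a central symmetry $\theta(\sigma)$ of $C^*(G)$. Commuting symmetries at distance less than $2$ are equal, so $\theta$ is a homomorphism. Let $t$ be the weak operator average of $\sigma\theta(\sigma)$ with respect to an invariant mean on the abelian group of symmetries in $Z(M)$. Then $\|t-I\|\le C\vp$ and $\sigma t=t\theta(\sigma)$. The polar part $s$ of $t$ satisfies $s\theta(\sigma)s^*=\sigma$. This proves the result, since the symmetries span a dense subspace of $Z(M)$.
\end{proof}

We now come to the main result.

\begin{thm}\label{thm5.2}
There are absolute constants $\vp_0>0$ and $C$ with the following property. Let $M$ be any von Neumann algebra on $H$, and let $G$ be a closed subgroup of $U(H)$ with $U(M)\subseteq_\vp G\subseteq_\vp U(M)$, where $0<\vp\le\vp_0$. Then $N=C^*(G)$ is a von Neumann algebra, and
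\begin{equation}\label{eq5.4}
d(M,N)\le C\vp,\qquad SU(N)\subseteq G\subseteq U(N).
\end{equation}
\end{thm}

\begin{proof}
We are free to conjugate $G$ by unitaries within $C\vp$ of $I$. By Lemma \ref{lem5.1} we may assume that $Z=Z(M)$ is contained in the center of $N$. Let $z_1,z_2\in Z$ be the units of the type I$_1$ and type I$_2$ summands of $M$, and let $z_3=I-z_1-z_2$. Any of these which is zero is ignored below.

Choose $2\times2$ matrix units in $M$ whose diagonal sums to $z_2$, and $3\times3$ matrix units witnessing the admissibility of $Mz_3$. Let $\pi_2$ and $\pi_3$ be the corresponding representations \eqref{eq3.1} on $H$. Proposition \ref{pro3.2} gives unitaries $s_2$ and $s_3$ for these representations, and both commute with $Z$. Since $\pi_n$ is trivial on $(I-z_n)H$, conjugating by $z_1+s_2z_2+s_3z_3$ allows us to assume that $G$ contains both $\pi_2(SU(2))$ and $\pi_3(SU(3))$.

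We compare $Mz_k$ with $Nz_k=C^*(Gz_k)$ on $z_kH$. For $k=1$, Lemma \ref{lem2.2} (ii) applies to the group $U(Zz_1)Gz_1$ and gives $Nz_1=Mz_1$.

For $k=2$, consider the finite sums $\sum_j\lambda_jp_jg_j$, where $|\lambda_j|=1$, $g_j\in G$, and the $p_j\in Z$ are projections with sum $z_2$. They form a group of unitaries on $z_2H$, each within $C\vp$ of $U(Mz_2)$. Now $Mz_2=C(X,\mathbb M_2)$ for a totally disconnected compact space $X$, and this group contains every locally constant function from $X$ to $U(2)$. Its closure therefore contains $U(Mz_2)$, and Lemma \ref{lem2.2} (ii) gives $Nz_2=Mz_2$.

For $k=3$, Theorem \ref{thm4.4} applies to the closure of $Gz_3$ and gives $d(Mz_3,Nz_3)\le C\vp$. Thus $d(M,N)\le C\vp$. By the Kaplansky density theorem and weak compactness of the unit ball of $M$, we have $N''\subseteq_{C\vp}M$. Then $N''\subseteq_{C\vp}N$, and so $N=N''$.

By Lemma \ref{lem2.1}, it remains to show that $[N,N]\subseteq\g$. The abelian summand contributes nothing. Let $B$ be the algebra \eqref{eq4.2} formed from $G$ and $\pi_3$. Since $\g$ commutes with $z_3$, we have $B\subseteq Nz_3$. Lemma \ref{lem4.2} gives $Mz_3\subseteq_{C\vp}B$, so $Nz_3\subseteq_{C\vp}B$ and hence $B=Nz_3$. Thus $[Nz_3,Nz_3]\subseteq\g$, by Lemma \ref{lem4.1}.

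Finally, $[Nz_2,Nz_2]$ lies in $E=\mathfrak{sl}_2\otimes Zz_2$. The closed subspace $E\cap\g$ contains $\mathfrak{sl}_2\otimes z_2$ and is invariant under $\Ad G$. Let $\sigma,\sigma'\in Mz_2$ be distinct Pauli matrices, let $p\in Zz_2$ be a projection, and put $u=p\sigma'+I-p$. Then
\begin{equation}\label{eq5.5}
p\sigma=\tfrac12(\sigma-u\sigma u^*).
\end{equation}
Replacing $u$ by a nearby element of $G$ shows that $p\sigma$ is within $C\vp$ of $E\cap\g$. Each contraction in $E$ is a sum of the three Pauli matrices with contractive coefficients in $Zz_2$. Each coefficient is a combination of four positive contractions, and these lie in the closed convex hull of the projections. Hence $E\subseteq_{C\vp}E\cap\g$, so $E\subseteq\g$, as required.
\end{proof}

\begin{thm}\label{thm5.3}
For each $\eta>0$ there is $\vp>0$ with the following property. If $M$ is any von Neumann algebra on any Hilbert space $H$, and $G$ is any subgroup of $U(H)$ whose Hausdorff distance from $U(M)$ is less than $\vp$, then there is a unitary $u$ with $\|u-I\|<\eta$ and
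\begin{equation}\label{eq5.6}
SU(M)\subseteq u\overline Gu^*\subseteq U(M).
\end{equation}
If $M$ has no finite type {\rm I} summand, then $u\overline Gu^*=U(M)$.
\end{thm}

\begin{proof}
Theorem \ref{thm5.2} and Lemma \ref{lem2.5} give \eqref{eq5.6}. For the last statement we recall why $SU(M)=U(M)$, treating the summands separately.

If $M$ is of type II$_1$ and $p\in M$ is a nonzero projection, then $pMp$ contains a unital copy of every $\mathbb M_k$. Thus $\lambda p+I-p\in SU(M)$ for every root of unity $\lambda$. Products of such unitaries are dense in $U(M)$ by the spectral theorem.

If $M$ is properly infinite, then $M=[M,M]$ by \cite{H}. Each skew-adjoint element is then a sum of commutators of skew-adjoint elements, and so belongs to $L(SU(M))$ by the Trotter formulas.
\end{proof}

As an application, we obtain a rigidity statement for representations in which neither linearity nor continuity is assumed.

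\begin{cor}\label{cor5.4}
Let $M$ be a von Neumann algebra, and let $\Gamma$ be a subgroup of $U(M)$ with $U(M)\subseteq_\vp\Gamma$, where $\vp$ is small. If a group homomorphism $\phi\colon\Gamma\to U(H)$ satisfies $\|\phi(g)-g\|\le\vp$ for all $g\in\Gamma$, then $\phi$ is conjugation by a unitary.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm5.3}, with $\eta=1/2$, to the algebra $\{x\oplus x\colon x\in M\}$ and the group $\{g\oplus\phi(g)\colon g\in\Gamma\}$. The resulting unitary $u=(u_{ij})$ on $H\oplus H$ has invertible diagonal entries. For each $g\in\Gamma$ there is $w\in U(M)$ with $u(g\oplus\phi(g))=(w\oplus w)u$, so $u_{11}g=wu_{11}$ and $u_{22}\phi(g)=wu_{22}$. Hence $t=u_{22}^{-1}u_{11}$ satisfies $tg=\phi(g)t$ for all $g\in\Gamma$, and its polar part implements $\phi$.
\end{proof}

\end{document}
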